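\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{observation}[thm]{Observation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}
\title[The Kummer construction for Calabi--Yau orbifolds]{The Kummer construction for arbitrary Calabi--Yau orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the Ricci-flat K\"ahler metrics on a crepant resolution of a compact Calabi--Yau orbifold as the exceptional fibres shrink, with no restriction on the dimension or on the singular set. We prove sharp curvature bounds, identify the metric near each fibre with a complete model up to an explicit error, and compute the leading correction away from the fibres. In particular, this extends the Kummer construction to the Hilbert scheme of any number of points on a K3 surface.
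\end{abstract}

\keywords{Calabi--Yau metric. Crepant resolution. QALE metric. Hilbert scheme.}
\subjclass{53C25. 53C26. 32Q25.}

\maketitle
\tableofcontents

\section{Introduction}
Yau's theorem \cite{Yau} provides a Ricci-flat metric in every K\"ahler class of a compact K\"ahler manifold with vanishing first Chern class, but says little about the shape of that metric. The classical case in which one can say more is a Kummer surface with small exceptional curves. There the metric is nearly flat away from the curves, and is close to a rescaled Eguchi--Hanson metric near each of them. A similar picture is expected on any crepant resolution of a Ricci-flat K\"ahler orbifold, with Joyce's \emph{quasi-asymptotically locally Euclidean} (QALE) metrics \cite{J2} as the local models. The difficulty is that the strata of the singular set meet one another, to arbitrary depth. This happens for both of Beauville's series of compact hyperk\"ahler manifolds \cite{Bea}.

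In this paper we establish the picture for all orbifolds. Let $(X,\omega_0)$ be a compact Ricci-flat K\"ahler orbifold of dimension $n$, with singular set $\Sigma\neq\emptyset$, and let $\rho$ be the distance to $\Sigma$. Let $\pi:Y\to X$ be a crepant resolution, and let $E$ be an effective exceptional real divisor such that $-E$ is $\pi$-ample. For small $t>0$, let $\omega_t$ be the Ricci-flat metric on $Y$ in the class $\pi^*[\omega_0]-t[E]$.

\begin{thm*}[Theorems \ref{thm: metric}, \ref{thm: model} and \ref{thm: leading}]
The following hold for all small $t$.
\begin{enumerate}
\item We have $C^{-1}t^{-1}\le \sup_Y|\Rm(\omega_t)|\le Ct^{-1}$, and the injectivity radius of $\omega_t$ is at least $C^{-1}\sqrt t$.
\item Where $\rho\ge C\sqrt t$, we have $|\nabla^k(\omega_t-\omega_0)|\le C_k\,t^2\rho^{-4-k}$.
\item Let $x\in\Sigma$ have isotropy group $G$ and normal coordinates $z$. There is a complete Ricci-flat K\"ahler metric $\omega_x$ on a crepant resolution of $\C^n/G$ whose rescalings $\omega_{x,t}$ satisfy
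\[
|\nabla^k(\omega_t-\omega_{x,t})|_{\omega_t}\le C_k\,t^{-k/2}\bigl(|z|+t^{1/3}\bigr)
\]
on a neighbourhood of $\pi^{-1}(x)$ which does not depend on $t$.
\item On compact subsets of $X\setminus\Sigma$ we have $\omega_t=\omega_0+t^2dd^cv+o(t^2)$, where $v$ is the Green potential of the codimension two part of $\Sigma$, with explicit multiplicities.
\end{enumerate}
\end{thm*}

The metric $\omega_x$ is Joyce's metric whenever his existence theorem applies to its class (Proposition \ref{prop: Joyce}). Since $\Sigma$ is compact, (2) and (3) describe $\omega_t$ on all of $Y$, to any prescribed relative accuracy, by $\omega_0$ and finitely many models. For Hilbert schemes the description is explicit.

\begin{prop*}[Example \ref{eg: Hilbert}]
Let $(S,\omega_S)$ be a Ricci-flat K3 surface with Green function $\mathcal G$, and let $E\subset S^{[N]}$ be the divisor of non-reduced subschemes. Near the subschemes with cycle $\sum N_ix_i$, the hyperk\"ahler metric $\omega_t$ on $S^{[N]}$ is modelled on the product of Nakajima's metrics on $\prod_i(\C^2)^{[N_i]}$. Away from $E$,
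\[
\omega_t=\sum_i\operatorname{pr}_i^*\omega_S+4t^2\,dd^c\sum_{i<j}\mathcal G(x_i,x_j)+o(t^2).
\]
\end{prop*}

The problem of describing Ricci-flat metrics as the K\"ahler class degenerates goes back to Yau, McMullen and Wilson; see the introduction of \cite{Tos}. Earlier work on it is of three kinds. First, there are general convergence theorems: Tosatti \cite{Tos} proved smooth convergence away from the exceptional set, and Ruan and Zhang \cite{RZ} proved Gromov--Hausdorff convergence to the orbifold. These do not describe the metric near the exceptional set.

Second, there are gluing constructions. For Kummer surfaces see \cite{Top,LeS,Don}, and for isolated singularities in higher dimensions see \cite{AS,HS,Ben}. Non-isolated singularities have been treated through the holonomy groups $G_2$ and $\operatorname{Spin}(7)$, and so in real dimension at most eight. Joyce \cite{J1} glues QALE spaces into flat orbifolds, while Joyce and Karigiannis \cite{JK} and Majewski \cite{Maj} glue families of ALE spaces along smooth strata of curved orbifolds. To our knowledge, neither (1) nor (3) was known for orbifolds of arbitrary depth, or even for $S^{[N]}$ with $N\ge3$.

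Finally, the non-compact models have been studied by Joyce \cite{J2}, Nakajima \cite{Nak}, Carron \cite{Car}, and Conlon, Degeratu and Rochon \cite{CDR}. The last of these papers also glues K\"ahler metrics along strata of any depth, in order to prove existence theorems. We claim no novelty for the models themselves.

Our proof does not construct an accurate approximate solution. It rests on two observations:
\begin{enumerate}
\item holomorphic vector fields lift to a crepant resolution, so that at every scale $\eps$ the resolution is covered by copies of the same finitely many pieces;
\item since $\Sigma$ has real codimension at least four, a bounded error in the volume form on the $\eps$-neighbourhood of $\Sigma$ changes the potential only by $O(\eps^2)$.
\end{enumerate}
We take $\eps$ to be a fixed multiple of $\sqrt t$. Then $O(\eps^2)$ is exactly the accuracy needed for a scale-invariant second order estimate. The pieces are patched by taking maxima, as in Richberg's regularization \cite{Ric}, and the use of a singular barrier in the second order estimate goes back to Tsuji \cite{Tsu}.

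Section \ref{sec: background} collects the analytic results that we use, and section \ref{sec: preliminary} explains why the most obvious gluing fails. In section \ref{sec: cells} we introduce the local pieces, which we call cells. We prove the uniform estimates in section \ref{sec: estimates}, compare $\omega_t$ with the models in section \ref{sec: models}, and compute the leading term in section \ref{sec: leading}. Section \ref{sec: examples} identifies the models with known metrics and gives examples.

\subsection{Conventions and notation}
The orbifold $X$ is connected and locally of the form $\C^n/G$ with $G\subset \operatorname{SU}(n)$ finite. In each chart, $\Sigma$ is therefore a finite union of linear subspaces of complex codimension at least two. The hypothesis on $E$ means that $E=\sum_a\kappa_aE_a$, where $\kappa_a>0$ and each $E_a$ is an effective exceptional integral divisor with $-E_a$ relatively ample. Each $E_a$ has support $\pi^{-1}(\Sigma)$. Such divisors exist whenever $\pi$ is projective. We keep $E$ fixed, so we do not treat degenerations in which different exceptional curves shrink at different rates. We identify $Y\setminus E$ with $X\setminus\Sigma$.

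We normalize $dd^c$ so that $dd^c\log|f|^2$ is the current of integration on the divisor of $f$. We write $\Delta_\omega=\tr_\omega dd^c$ and $\beta=dd^c|z|^2$. Averages are denoted by $\avg$. The positive constants $C$ and $c$ never depend on $t$ or $\eps$, and $a\asymp b$ means $C^{-1}b\le a\le Cb$.

\section{Background: Ricci-flat metrics}
\label{sec: background}
By the $dd^c$-lemma there is a unique function $u_t$ with
\[
\omega_t+t[E]=\pi^*\omega_0+dd^cu_t,\qquad \sup u_t=0.
\]
Concretely, let $\phi_0$ be a local potential of $\omega_0$, let $\xi_a$ be a local equation of $E_a$, and write $\log|\xi|^2=\sum\kappa_a\log|\xi_a|^2$. Then $\phi_0+u_t-t\log|\xi|^2$ is a smooth potential of $\omega_t$. Note that functions which are smooth on the orbifold, such as $\phi_0$, are in general only continuous on $Y$.

Since $\pi$ is crepant, $\omega_0^n$ extends to a smooth positive volume form on $Y$ with vanishing Ricci form. Hence $\omega_t^n/\omega_0^n$ is constant. As $\pi^*[\omega_0]^{n-1}\cdot E=0$, we obtain
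\begin{equation}\label{eq: MA}
\omega_t^n=\lambda_t\,\omega_0^n,\qquad \lambda_t=1+O(t^2).
\end{equation}

We will use the following known results.

\begin{enumerate}
\item[(A)] \emph{Diameter and Green function.} Ricci-flat K\"ahler metrics on a fixed compact manifold whose classes lie in a bounded set have bounded diameter \cite[Theorem 3.1]{Tos}. By volume comparison, $\omega_t$-balls of radius $r\le1$ therefore have volume at least $cr^{2n}$. When the Ricci curvature is non-negative, the Green function is bounded below by $-C\operatorname{diam}^2/\vol$ \cite[Theorem 3.2]{BM}. Consequently, for a constant $a\ge 0$,
\[
\Delta_{\omega_t}F\ge-a\ \text{ on }Y\quad\Longrightarrow\quad \sup F\le\avg F+Ca.
\]
The same holds on the fixed orbifold $(X,\omega_0)$, whose Green function is bounded below and is $O(d^{2-2n})$.

\item[(B)] \emph{Mean value inequality.} Let $M$ be complete with non-negative Ricci curvature. If $\Delta F\ge-a$ on $B(y,r)\subset M$, with $a\geq 0$, then
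\[
F(y)\le C\bigl(\avg_{B(y,r)}|F|+ar^2\bigr),
\]
where $C$ depends only on the dimension. For $a=0$ this is due to Li and Schoen \cite{LS}. The general case follows by working on $M\times\R$ and adding a multiple of the square of the last coordinate.

\item[(C)] \emph{Chern--Lu inequality} \cite{Lu}. If $\omega$ is a Ricci-flat K\"ahler metric and $h$ is a K\"ahler metric, then $\Delta_\omega\log\tr_\omega h\ge-K\tr_\omega h$, where $K\ge0$ depends only on a bound for the curvature of $h$.

\item[(D)] \emph{Local estimates.} A Ricci-flat K\"ahler metric on the unit ball of $\C^n$ with $C^{-1}\beta\le\omega\le C\beta$ is bounded in $C^k$ on the ball of radius $1/2$, in terms of $n$, $k$ and $C$. See for example \cite{SW}.
\end{enumerate}

Two elementary facts will also be used repeatedly. If $\omega$ and $\omega'=\omega+dd^c\varphi$ are positive and $\omega'^n=e^f\omega^n$, then
\begin{equation}\label{eq: linear}
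\Delta_\omega\varphi\ge n(e^{f/n}-1),\qquad \int_0^1\Delta_{(1-\tau)\omega+\tau\omega'}\,\varphi\;d\tau=f.
\end{equation}
The first is the arithmetic--geometric mean inequality, and we view the second as a linear equation for $\varphi$. Also, proper analytic subsets are polar. So if a function is bounded above and satisfies $\Delta_\omega F\ge a$ outside such a subset, for a constant $a$, then the inequality holds everywhere in the sense of distributions.

\section{A preliminary approach to gluing}
\label{sec: preliminary}
This section serves only as motivation. Take $X=S^3/\mathfrak S_3$ and $Y=S^{[3]}$. Where only two of the three points are close, $Y$ is a family of Eguchi--Hanson spaces. It is tempting to approximate $u_t$ by a sum of three Eguchi--Hanson corrections, one for each pair of points. Such a sum has the singularities of
\[
2t\log\prod_{i<j}|x_i-x_j|^2.
\]
However, $Y$ is the blow-up of the ideal generated by products of two alternating functions \cite{Hai}. Thus $u_t$ has the singularities of $2t\log\sum|f|^2$, where $f$ runs over generators of the alternating functions. One of these is $\det(x_2-x_1,x_3-x_1)$, which vanishes to order two on the small diagonal, whereas $\prod_{i<j}|x_i-x_j|$ vanishes to order three. The error is therefore unbounded, and the deepest stratum needs a model of its own.

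\begin{observation}
At a single scale $\eps$, a configuration breaks into clusters of size $O(\eps)$ which are well separated from each other. The resolution near the configuration then depends only on the numbers of points in the clusters. So there are finitely many local pictures, however the strata meet. We now show that this is true for every crepant resolution.
\end{observation}

\section{Cells}
\label{sec: cells}
Fix finitely many charts $B/G\subset X$, where $B\subset\C^n$ is a ball about the origin and $G\subset\operatorname{SU}(n)$. We assume that each chart extends to a larger ball, and that the sets $\frac12B/G$ cover $X$.

\begin{defn}
A \emph{cell of size $s$} is a ball $B(p,5s)\subset B$ in one of these charts which is disjoint from its translates by all elements of $G$ outside the stabilizer $H=G_p$. We give it the coordinate $w=(z-p)/s$. For $0<a\le5$ we let $U(a)\subset Y$ be the preimage of $\{|w|<a\}/H$.
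\end{defn}

\begin{prop}\label{prop: covering}
There is a constant $\Lambda$ with the following property. For all small $\eps$ and every $z\in\frac12B$, there is a cell with $|z-p|<s$ and $\eps\le s\le\Lambda\eps$.
\end{prop}

\begin{proof}
Start with $p_0=z$ and $s_0=\eps$. If $B(p_i,5s_i)$ is not a cell, some $g\notin G_{p_i}$ moves $p_i$ by less than $10s_i$. Every element of the group generated by $g$ and $G_{p_i}$ then moves $p_i$ by less than $10|G|s_i$. Let $p_{i+1}$ be the barycentre of the orbit of $p_i$ under this group, and let $s_{i+1}=11|G|s_i$. The inequality $|z-p_i|<s_i$ is preserved, and the stabilizer strictly increases. So the process stops after at most $|G|$ steps.
\end{proof}

We call a cell with $\eps\le s\le\Lambda\eps$ an \emph{$\eps$-cell}.

\begin{prop}\label{prop: types}
Up to isomorphism over $\{|w|<5\}/H$, the manifold $U(5)$ with its divisors $E_a$ depends only on the chart and on $H$. In particular there are finitely many types of cell.
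\end{prop}

\begin{proof}
First, an orbifold holomorphic vector field on an open subset of $X$ lifts to $Y$. Indeed, its contraction with a local invariant holomorphic volume form $\Omega$ is an invariant $(n-1)$-form. Invariant holomorphic forms extend to any resolution of a quotient singularity \cite[Lemma 1.11]{Ste}. Since $\Omega$ extends to $Y$ without zeros, the vector field extends as well.

The set of points of $B$ with stabilizer $H$ is a ball in $\Fix(H)$ with finitely many proper complex subspaces removed, so it is connected. As a cell may always be shrunk, two cells with the same $H$ are joined by a smooth path $(p_\tau,s_\tau)$ of such cells. The maps $w\mapsto p_\tau+s_\tau w$ are generated by the $H$-invariant affine vector fields $\dot p_\tau+(\dot s_\tau/s_\tau)(z-p_\tau)$. These lift to $Y$, and so does their flow, since $\pi$ is proper. The lifted flow preserves $\pi^{-1}(\Sigma)$, and by continuity it preserves the multiplicities of each $E_a$.
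\end{proof}

Since $-E_a$ is ample over the Stein space $\{|w|<5\}/H$, we can make the following choices, once for each type and with a common integer $m$. We choose finitely many holomorphic functions $f_{a,l}$ near $\overline{U(4)}$ which vanish on $mE_a$ and which, as sections of $\mathcal O(-mE_a)$, define an immersion into projective space. We put
\[
\psi=\sum_a\frac{\kappa_a}{m}\log\sum_l|f_{a,l}|^2,\qquad h=dd^c\psi-[E].
\]
Then $\psi-\log|\xi|^2$ is smooth, and $h$ is a K\"ahler metric near $\overline{U(4)}$. By Proposition \ref{prop: types}, every cell now carries such a pair $(\psi,h)$.

\begin{prop}\label{prop: comparison}
The following hold uniformly for all $\eps$-cells.
\begin{enumerate}
\item On $U(4)$ we have $\eps^{2n}h^n\asymp\omega_0^n$ and $|\psi|\le C(1+\log^+(\eps/\rho))$.
\item On $U(4)\cap\{\rho\ge\eps\}$ we have $h\asymp\eps^{-2}\omega_0$.
\item For a second $\eps$-cell, possibly in another chart, we have $|\psi-\psi'|\le C$ and $h\asymp h'$ on $U(3)\cap U'(3)$.
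\end{enumerate}
\end{prop}

\begin{proof}
We have $\omega_0\asymp\eps^2dd^c|w|^2$. By crepancy, $(dd^c|w|^2)^n$ is a smooth positive volume form on $U(5)$. In the coordinate $w$, the common zero set of the $f_{a,l}$ for fixed $a$ is the singular locus, which lies at distance at least $c\rho/\eps$. Thus (1) and (2) follow from the finiteness of types and the {\L}ojasiewicz inequality.

For (3), fix for each type finitely many coordinate balls $D'\Subset D\Subset U(4)$, with equations $\xi_a$ on each $D$, such that the $D'$ cover $\overline{U(3)}$. We take them so small that any $D$ which meets $U'(3)$ lies in $U'(4)$. This can be done independently of the second cell, because $\pi(U'(4))$ contains the $c\eps$-neighbourhood of $\pi(U'(3))$.

On such a ball $D$ the functions $f'_{a,l}$ are uniformly bounded and divisible by the fixed function $\xi_a^m$. By the maximum principle and the Cauchy estimates, the quotients $g_{a,l}=f'_{a,l}/\xi_a^m$ and their derivatives are uniformly bounded on $D'$. Hence $\sum_l|f'_{a,l}|^2\le C\sum_l|f_{a,l}|^2$ on $U(3)\cap U'(3)$. The reverse inequality holds by symmetry. This bounds $\psi-\psi'$, and shows that $\sum_l|g_{a,l}|^2\ge c$ on the overlap. It follows that
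\[
h'=\sum_a\frac{\kappa_a}m\,dd^c\log\sum_l|g_{a,l}|^2\le Ch
\]
there, and again the reverse inequality holds by symmetry.
\end{proof}

\section{Uniform estimates}
\label{sec: estimates}
Let $\sigma=\eps/(\rho+\eps)$. We begin with a barrier on the orbifold.

\begin{prop}\label{prop: barrier}
There is a function $b$ on $X$, of class $C^2$ in the orbifold sense, with
\[
\Delta_{\omega_0}b\ge\sigma^6-C\eps^4,\qquad |b|\le C\eps^2\sigma^2,\qquad |dd^cb|\le C\sigma^4.
\]
\end{prop}

\begin{proof}
In each chart, $\Sigma$ lies in finitely many subspaces of real codimension four. Hence $\int_{B(x,r)}\sigma^6\le C\eps^4r^{2n-4}$ for all $x$ and $r$. Let $b$ be the solution of $\Delta_{\omega_0}b=\sigma^6-\avg\sigma^6$ with mean zero. The first inequality follows.

Put $R=\rho(x)+\eps$, and express $b(x)$ by Green's formula. On $B(x,R/2)$ we have $\sigma\asymp\eps/R$, so this ball contributes at most $C\eps^6R^{-4}$. A dyadic annulus of radius $r\ge R/2$ contributes at most $C\eps^4r^{-2}$. Summing gives $|b(x)|\le C\eps^4R^{-2}$. Since $|\nabla\sigma^6|\le C\sigma^6/R$ on $B(x,R/2)$, the last inequality follows from the Schauder estimate on a ball of radius $cR$ in a chart.
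\end{proof}

Next we choose finitely many $\eps$-cells such that the sets $U_j(1)$ cover $\{\rho\le3\eps\}$, and each of them meets this set. We also choose a smooth function $\theta:X\to[0,1]$ with $|dd^c\theta|\le C\eps^{-2}$, equal to $1$ where $\rho\le\eps$ and to $0$ where $\rho\ge3\eps$. Put
\[
V_j=U_j(2),\qquad V_\infty=\{\rho>\eps\},\qquad \psi_\infty=0,\qquad h_\infty=\eps^{-2}\omega_0.
\]
From now on the indices $j$ and $k$ may take the value $\infty$. By Proposition \ref{prop: comparison} there is a constant $C_0$ such that $|\psi_j-\psi_k|\le C_0$ and $h_j\le e^{C_0}h_k$ on $\overline{V_j}\cap\overline{V_k}$. With $M=C_0+1$, define
\[
\Psi_j=\psi_j-M|w_j|^2\quad(j\ne\infty),\qquad \Psi_\infty=-4M\theta.
\]
The differences $\Psi_k-\Psi_j$ extend continuously across $E$, and have the following property:
\begin{equation}\label{eq: boundary}
\text{if $y\in\partial V_j$, then $y\in V_k$ and $(\Psi_k-\Psi_j)(y)>C_0$ for some $k$.}
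\end{equation}
Indeed, $\Psi_j=\psi_j-4M$ on $\partial V_j$. If $\rho(y)\le3\eps$ we choose $k$ with $y\in U_k(1)$, and otherwise we take $k=\infty$. In both cases $\Psi_k-\psi_k\ge-M$ at $y$, so the difference is at least $3M-C_0$.

We now relate $\eps$ to $t$ by $t=\eta^2\eps^2$, where $\eta$ is a small constant to be fixed in the next proof. We have $\sigma\ge c$ on $V_j$ for $j\neq\infty$, and also on the support of $\theta$. So for small $\eta$ the following hold on $V_j\setminus E$, with $C$ independent of $\eta$:
\begin{equation}\label{eq: positivity}
\omega_0+t\,dd^c\Psi_j\ge(1-C\eta^2\sigma^6)\,\omega_0,\qquad \omega_0+t\,dd^c\Psi_j\ge t\,h_j.
\end{equation}

\begin{prop}\label{prop: potential}
For a suitable fixed $\eta$, we have
\[
-Ct^2\rho^{-2}\le u_t\le0\ \text{ on }X\setminus\Sigma,\qquad |u_t-t\Psi_j|\le Ct\ \text{ on }V_j.
\]
\end{prop}

\begin{proof}
Put $\underline u_j=t\Psi_j+\eta b$. By \eqref{eq: positivity}, on $V_j\setminus E$ we have
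\[
\omega_0+dd^c\underline u_j\ge\omega_0+\gamma,\qquad \gamma=\eta\,dd^cb-C\eta^2\sigma^6\omega_0.
\]
Here $|\gamma|\le C\eta\sigma^4$, so $\omega_0+\gamma$ is positive for small $\eta$, and
\[
\frac{(\omega_0+\gamma)^n}{\omega_0^n}\ge1+\tr_{\omega_0}\gamma-C|\gamma|^2\ge1+(\eta-C\eta^2)\sigma^6-C\eps^4.
\]
We fix $\eta$ so that the middle term is non-negative. From here on $\eps\asymp\sqrt t$. By \eqref{eq: MA} and \eqref{eq: linear}, the function $F_j=\underline u_j-u_t$ satisfies
\[
\Delta_{\omega_t}F_j\ge-Ct^2
\]
on $V_j\setminus E$. It is continuous on $\overline{V_j}$, so the inequality holds on all of $V_j$.

Let $F(y)$ and $\underline u(y)$ be the maxima of $F_j(y)$ and $\underline u_j(y)$ over those $j$ with $y\in V_j$. By \eqref{eq: boundary}, $F_j$ does not attain this maximum near $\partial V_j$. Hence $F$ is continuous and $\Delta_{\omega_t}F\ge-Ct^2$ on $Y$. By (A),
\begin{equation}\label{eq: Green}
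\underline u-u_t\le\avg\underline u-\avg u_t+Ct^2.
\end{equation}
By \eqref{eq: MA}, these averages may be taken with respect to $\omega_0^n$.

The functions $\Psi_j$ are non-zero only where $\rho\le C\eps$. So Propositions \ref{prop: comparison} and \ref{prop: barrier} give $|\underline u|\le Ct^2\rho^{-2}$, and $\rho^{-2}$ is integrable. On the other hand, \eqref{eq: linear} gives $\Delta_{\omega_0}u_t\ge-Ct^2$ on $X$, so that $0=\sup u_t\le\avg u_t+Ct^2$. The right side of \eqref{eq: Green} is therefore at most $Ct^2$. This proves both lower bounds for $u_t$.

It remains to show that $u_t\le t\Psi_j+Ct$, which is clear for $j=\infty$. On a cell, subtract from a potential of $\omega_0$ its first order Taylor polynomial at the centre. This gives an $H$-invariant potential $\phi_0$ with $|\phi_0|\le Ct$. The function $\varphi=(\phi_0+u_t)/t-\psi_j$ is smooth on $U_j(4)$, and satisfies $h_j+dd^c\varphi>0$ and $\varphi\le C-\psi_j$. As $\psi_j$ is one of finitely many integrable functions, the sub-mean value inequality gives $\varphi\le C$ on $U_j(2)$.
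\end{proof}

\begin{thm}\label{thm: metric}
On every $\eps$-cell we have
\begin{equation}\label{eq: cell bounds}
t^{-1}\omega_t\asymp h\ \text{ and }\ |t^{-1}u_t-\psi|\le C\ \text{ on }U(3),\qquad \|t^{-1}\omega_t\|_{C^k(U(2),h)}\le C_k.
\end{equation}
In particular $|\nabla^k\Rm(\omega_t)|\le C_kt^{-1-k/2}$, and the injectivity radius is at least $c\sqrt t$. Moreover, where $\rho\ge2\eps$,
\begin{equation}\label{eq: decay}
|\nabla^ku_t|_{\omega_0}\le C_k\,t^2\rho^{-2-k}.
\end{equation}
\end{thm}

\begin{proof}
Put $\omega=t^{-1}\omega_t$. The metrics $h_j$ have uniformly bounded curvature, so (C) holds for all of them with one constant $K$. Let $A=K+1$, and consider the continuous functions
\[
Q_j=\log\tr_\omega h_j+A(\Psi_j-t^{-1}u_t)\quad\text{on }\overline{V_j}.
\]
By (C) and \eqref{eq: positivity}, on $V_j\setminus E$ we have
\[
\Delta_\omega Q_j\ge-K\tr_\omega h_j+A(\tr_\omega h_j-n)=\tr_\omega h_j-An.
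\]
Choose $j$ and $y\in\overline{V_j}$ so that $Q_j(y)$ is as large as possible. If $y\in\partial V_j$, then \eqref{eq: boundary} gives an index $k$ with $Q_k(y)-Q_j(y)>-C_0+AC_0\ge0$. So $y\in V_j$. If $\tr_\omega h_j>An$ at $y$, then $Q_j$ is strictly subharmonic near $y$, whether or not $y$ lies on $E$, and this is impossible at a maximum. Thus $\tr_\omega h_j\le An$ at $y$.

By Proposition \ref{prop: potential} the second term of each $Q_k$ is uniformly bounded. It follows that $\tr_\omega h_k\le C$ on $V_k$ for all $k$. Since $\omega^n\asymp h_k^n$, we get $\omega\asymp h_k$. The sets $V_k$ cover $Y$, so Propositions \ref{prop: comparison} and \ref{prop: potential} give the first two bounds of \eqref{eq: cell bounds} on any $\eps$-cell. The third follows from (D). Every point of $Y$ lies in $U(1)$ for some $\eps$-cell, which gives the bounds on curvature and injectivity radius.

Finally, consider a point with $\rho\ge2\eps$, and a ball of radius $c\rho$ about it in a chart. There $\omega_t\asymp\omega_0$, so by (D) all derivatives of $\omega_t$ are bounded after rescaling the ball to unit size. We apply the Schauder estimates to the linear equation in \eqref{eq: linear}, with $\varphi=u_t=O(t^2\rho^{-2})$ and $f=\log\lambda_t=O(t^2)$. This gives \eqref{eq: decay}.
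\end{proof}

By \eqref{eq: cell bounds}, a path from $U(1)$ to the complement of $U(2)$ has $\omega_t$-length at least $c\sqrt t$, while $\pi(U(2))$ has diameter at most $C\sqrt t$. Subdividing paths, we obtain
\begin{equation}\label{eq: distance}
d_{\omega_0}(\pi(y),\pi(y'))\le C\bigl(d_{\omega_t}(y,y')+\sqrt t\bigr).
\end{equation}

\section{The local models}
\label{sec: models}
Fix $x\in\Sigma$, with isotropy group $G$. Choose a chart centred at $x$ in which $\omega_0$ has a $G$-invariant potential $\phi_0=|z|^2+O(|z|^4)$, and include it among the charts of section \ref{sec: cells}. By Proposition \ref{prop: types}, the cells centred at the origin are identified with each other by dilations. The resolution of $B/G$ therefore extends uniquely to a crepant resolution
\[
Y_x\to\C^n/G
\]
to which the dilations lift. The divisor $E$ extends invariantly to $Y_x$, and the translations by $\Fix(G)$ also lift. We identify the neighbourhoods of the central fibre in $Y$ and $Y_x$. By dilating into the chart, we see that section \ref{sec: cells} applies to $Y_x$ at every scale. On $Y_x$ we let $\rho$ denote the Euclidean distance to the singular set; near $x$ it is comparable to our previous function $\rho$.

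Let $\delta_t$ be the dilation $z\mapsto\sqrt t\,z$. The metrics $t^{-1}\delta_t^*\omega_t$ are defined on open sets which exhaust $Y_x$. By \eqref{eq: cell bounds}, along some sequence $t\to0$ they converge smoothly on compact sets, together with their local potentials. We obtain a K\"ahler metric $\omega_x$ on $Y_x$ and a function $u_x=\lim t^{-1}\delta_t^*u_t$ such that
\begin{equation}\label{eq: model}
\omega_x+[E]=\beta+dd^cu_x,\qquad \omega_x^n=\beta^n,\qquad -C\rho^{-2}\le u_x\le0.
\end{equation}
For all $t>0$, put
\[
\omega_{x,t}=t\,(\delta_t^{-1})^*\omega_x,\qquad u_{x,t}=t\,u_x\circ\delta_t^{-1}.
\]
The estimates \eqref{eq: cell bounds}, \eqref{eq: decay} and \eqref{eq: distance} are scale-invariant, so they hold on $Y_x$ for $\omega_{x,t}$, $u_{x,t}$ and $\beta$. Likewise, by (A), all balls of radius $r$ have volume at least $cr^{2n}$. In particular $\omega_x$ is complete and Ricci-flat, with Euclidean volume growth.

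\begin{thm}\label{thm: model}
For all small $t$, on a fixed neighbourhood of $\pi^{-1}(x)$ we have
\[
|\nabla^k(\omega_t-\omega_{x,t})|_{\omega_t}\le C_k\,t^{-k/2}\bigl(|z|+t^{1/3}\bigr).
\]
Consequently $t^{-1}\delta_t^*\omega_t\to\omega_x$ without passing to a subsequence, and $\sup_Y|\Rm(\omega_t)|\ge c\,t^{-1}$.
\end{thm}

\begin{proof}
Let $y$ lie over $z_0$, and put $r=|z_0|+t^{1/3}$, which we may assume to be small. By Proposition \ref{prop: covering}, we have $y\in U(1)$ for a cell of size $s\asymp\sqrt{t/r}$. Then $s/\sqrt t$ is large, and $s\le Cr$ because $t\le r^3$. Thus $|z|\le Cr$ on the cell.

Let $\ell$ be the first order Taylor polynomial of $\phi_0-|z|^2$ at the centre of the cell. It is the real part of an $H$-invariant holomorphic function. Hence
\[
\varphi=(\phi_0+u_t)-(|z|^2+u_{x,t})-\ell
\]
is smooth on $U(5)$, and $\omega_t=\omega_{x,t}+dd^c\varphi$. On the cell we have $|\phi_0-|z|^2-\ell|\le Cr^2s^2$ and $|u_t|+|u_{x,t}|\le Ct^2\rho^{-2}$. Therefore
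\[
\avg_{U(5)}|\varphi|\le C(r^2s^2+t^2s^{-2})\le Ctr.
\]
The function $f=\log(\omega_t^n/\omega_{x,t}^n)=\log(\lambda_t\omega_0^n/\beta^n)$ is pluriharmonic on $U(5)$, and $|f|\le Cr^2$. By \eqref{eq: linear},
\[
\Delta_{\omega_{x,t}}\varphi\ge-Cr^2,\qquad \Delta_{\omega_t}(-\varphi)\ge-Cr^2.
\]
For either metric, a ball of radius $cs$ about a point of $U(2)$ lies in $U(5)$, by \eqref{eq: distance}, and its volume is comparable to that of $U(5)$. Applying (B) once for each metric, we find that
\[
|\varphi|\le C(tr+r^2s^2)\le Ctr\quad\text{on }U(2).
\]

Now choose an $\eps$-cell with $y\in U'(1)$. It is contained in $U(2)$, because $s/\sqrt t$ is large. By \eqref{eq: cell bounds}, the linear equation \eqref{eq: linear} for $\varphi/t$ is uniformly elliptic on $U'(2)$, with coefficients bounded in every $C^k$. Since $f$ is pluriharmonic, its $C^k$ norms there are $O(r^2)$. The Schauder estimates give $\|\varphi/t\|_{C^{k+2}(U'(1),h')}\le C_kr$, which is the required inequality.

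Finally, $\omega_x$ is not flat. Otherwise, having Euclidean volume growth, $Y_x$ would be $\C^n$, but it contains a compact curve. This gives the lower bound for the curvature.
\end{proof}

To identify the models we will use the following characterization.

\begin{prop}\label{prop: uniqueness}
Let $\omega'$ be a Ricci-flat K\"ahler metric on $Y_x$ which is cohomologous to $\omega_x$. Suppose that $\omega'\asymp\omega_x$, and that $|\omega'-\beta|\le C\rho^{-4}$ for large $\rho$. Then $\omega'=\omega_x$.
\end{prop}

\begin{proof}
The function $\log(\omega'^n/\beta^n)$ extends to a bounded pluriharmonic function on $\C^n$, and tends to zero as $\rho\to\infty$. So $\omega'^n=\beta^n$.

Regard $\omega'$ as a closed positive current on $\C^n$, extended by zero across the singular set. Its mass on unit balls is uniformly bounded, since this holds for $\omega_x$ by \eqref{eq: model}. Together with the decay assumption, this gives
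\[
\int_{|z|<R}|\omega'-\beta|\le CR^{2n-3}\qquad(R\ge1).
\]
The Newtonian potential of $\tr_\beta\omega'-n$ therefore converges. It is a $G$-invariant function $u'$ with $\Delta_\beta u'=\tr_\beta\omega'-n$ and $\avg_{|z|<R}|u'|\le C/R$. The closed $(1,1)$-current $\omega'-\beta-dd^cu'$ has zero trace, so its coefficients are harmonic. Their convolutions with a radial bump function of radius $R$ and integral one tend to zero as $R\to\infty$. Hence $\omega'=\beta+dd^cu'$.

Quotient singularities are rational, so $H^1(Y_x,\mathcal O)=0$, and $\omega'-\omega_x=dd^c\varphi$ for a smooth function $\varphi$ on $Y_x$. The function $u'-u_x-\varphi$ is pluriharmonic away from the singular set. By Hartogs' theorem it is the real part of an invariant entire function, so $u'-u_x$ is smooth on $Y_x$. By \eqref{eq: linear}, $u'-u_x$ is subharmonic for $\omega_x$ and superharmonic for $\omega'$. By \eqref{eq: distance} and the volume bound, the average of $|u'-u_x|$ over a large ball of either metric tends to zero. Now (B) gives $u'=u_x$.
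\end{proof}

In particular, $\omega_x$ equals its translates by $\Fix(G)$. The difference between $u_x$ and a translate is then pluriharmonic, and its averages over large balls tend to zero. So $u_x$ is also invariant under these translations.

\section{The leading term}
\label{sec: leading}
Let $Z$ be an irreducible component of $\Sigma$ of codimension two. Let $Z^\circ\subset Z$ be the dense open set of points $x$ at which $\Fix(G)$ has codimension two. At such a point $Y_x=\C^{n-2}\times W$, where $W$ is the minimal resolution of $\C^2/G$. The divisor $E$ restricts to a compact divisor $E_W$ on $W$, and we put $e_Z=-E_W^2>0$.

\begin{thm}\label{thm: leading}
Let $v$ be a solution of the following equation of measures on $X$:
\[
dd^cv\wedge\omega_0^{n-1}=\frac{n-1}2\sum_Ze_Z\,[Z]\wedge\omega_0^{n-2}-c_X\,\omega_0^n,
\]
where the constant $c_X$ makes the total mass zero. Then $t^{-2}(\omega_t-\omega_0)\to dd^cv$ smoothly on compact subsets of $X\setminus\Sigma$.
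\end{thm}

\begin{proof}
We first compute on $W$. For $x\in Z^\circ$, the function $u=u_x$ depends only on the variable $z\in\C^2$. Thus $\omega_x$ is the product of a flat metric and a metric $\omega_W$ with $\omega_W^2=\beta^2$. We claim that
\begin{equation}\label{eq: mass}
\int_{\C^2/G}dd^cu\wedge\beta=\frac{e_Z}2.
\end{equation}
Let $\chi$ be a smooth function which vanishes near $E_W$ and equals $1$ outside a compact set. Put $\beta'=dd^c(\chi|z|^2)$ and
\[
\alpha=\omega_W-\beta'=dd^c\bigl(u+(1-\chi)|z|^2\bigr)-[E_W].
\]
By \eqref{eq: decay} and Stokes' theorem, $\int_W\alpha^2=-\int_{E_W}\alpha=-e_Z$. Also
\[
\int_W(2\alpha\wedge\beta'+\alpha^2)=\int_W(\beta^2-\beta'^2)=0.
\]
So $\int_W\alpha\wedge\beta'=e_Z/2$. This integral and the left side of \eqref{eq: mass} both equal the limit of the integrals of $d^cu\wedge\beta$ over $\{|z|=R\}/G$, which proves the claim.

Now consider the measures $\mu_t=t^{-2}dd^cu_t\wedge\omega_0^{n-1}$ on $X$. We know that $\mu_t\ge-C\omega_0^n$ and $|u_t|\le Ct^2\rho^{-2}$. Testing against cut-off functions gives
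\begin{equation}\label{eq: growth}
|\mu_t|(B(x,r))\le Cr^{2n-4}\quad\text{for all $x$ and $r$.}
\end{equation}
Along a subsequence of any sequence $t\to0$, the functions $t^{-2}u_t$ converge in $L^1$, and smoothly away from $\Sigma$ by \eqref{eq: decay}. The measures $\mu_t$ then converge weakly to a measure $\mu$ of total mass zero. It suffices to show that $\mu$ is the measure in the statement.

Expanding \eqref{eq: MA} and using \eqref{eq: decay}, we find that where $\rho\ge2\eps$,
\[
\mu_t=\Bigl(\frac{\lambda_t-1}{nt^2}+O(t^2\rho^{-8})\Bigr)\omega_0^n.
\]
Hence $\mu$ is a constant multiple of $\omega_0^n$ away from $\Sigma$. For large $R$, the error term has mass $O(R^{-4})$ on $\{\rho\ge R\sqrt t\}$. By \eqref{eq: growth}, $\mu$ has no mass on $\Sigma\setminus\bigcup Z^\circ$, which has real codimension at least six.

It remains to consider $\mu_t$ on $\{\rho<R\sqrt t\}$ near a compact subset of $Z^\circ$. For $x\in Z^\circ$, let $D_t(x)$ be the set of points of this tube whose nearest point in $Z$ lies in $B(x,\sqrt t)$. Put
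\[
a_t(x)=\mu_t(D_t(x))\Big/\int_{Z\cap B(x,\sqrt t)}\omega_0^{n-2}.
\]
For fixed $R$ these functions are bounded, by \eqref{eq: growth}. By Fubini's theorem, for a continuous function $\zeta$ whose support meets $\Sigma$ only in $Z^\circ$,
\[
\int_{\{\rho<R\sqrt t\}}\zeta\,d\mu_t=\int_Z\zeta\,a_t\,\omega_0^{n-2}+o(1).
\]
By Theorem \ref{thm: model} and Proposition \ref{prop: potential}, the currents $t^{-1}\delta_t^*dd^cu_t$ at $x$ converge weakly to $dd^cu_x$. So for each $x$,
\[
a_t(x)\to(n-1)\int_{\{|z|<R\}/G}dd^cu_x\wedge\beta,
\]
where the integral is taken in the transverse $\C^2$. We apply dominated convergence, let $R\to\infty$, and use \eqref{eq: mass}. This shows that $\mu=\frac{n-1}2e_Z\,\omega_0^{n-2}$ on $Z^\circ$.
\end{proof}

\section{Comparison with QALE metrics, and examples}
\label{sec: examples}
Joyce proved that on a crepant resolution of $\C^n/G$, every class which contains a QALE K\"ahler metric contains a unique Ricci-flat one \cite[Theorem 3.3]{J2}.

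\begin{prop}\label{prop: Joyce}
A Ricci-flat QALE K\"ahler metric $\omega'$ on $Y_x$ in the class $-[E]$, asymptotic to $\beta$, is equal to $\omega_x$.
\end{prop}

\begin{proof}
Let $V$ be the fixed space of a subgroup of $G$, and let $H$ be its pointwise stabilizer. Let $d_V$ be the distance to the fixed spaces which do not contain $V$. By \cite[\S2]{J2}, where $d_V$ is large, $\omega'$ differs by $O(d_V^{-2}(1+\rho)^{-2})$ from the product of the flat metric on $V$ and a QALE metric on the resolution of $V^\perp/H$. For $V=\Fix(G)$ it is exactly such a product.

Taking $V=\C^n$ gives $|\omega'-\beta|\le C\rho^{-4}$ for large $\rho$. Next, $\omega'\asymp h$ uniformly on cells of size comparable to one. For cells within a bounded distance of $\Fix(G)$, this follows from translation invariance, compactness and Proposition \ref{prop: comparison}. On any other such cell, $d_V$ is large for some $V\supsetneq\Fix(G)$, and the assertion follows by induction on the codimension of $\Fix(G)$. By \eqref{eq: cell bounds} we conclude that $\omega'\asymp\omega_x$, and Proposition \ref{prop: uniqueness} applies.
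\end{proof}

\begin{eg}\label{eg: Hilbert}
Let $(S,\omega_S)$ be a Ricci-flat K3 surface, and let $X=S^N/\mathfrak S_N$ with the product metric. The Hilbert--Chow morphism $S^{[N]}\to X$ is a crepant resolution, and minus its exceptional divisor $E$ is relatively ample. At $x=\sum N_ix_i$, using normal coordinates on $S$ at the points $x_i$, we have $Y_x=\prod_i(\C^2)^{[N_i]}$.

Each factor carries Nakajima's hyperk\"ahler quotient metric \cite{Nak}. Carron \cite{Car} proved that, after splitting off the flat centre of mass, this is Joyce's QALE metric. Products of QALE metrics are QALE. So by Proposition \ref{prop: Joyce}, $\omega_{x,t}$ is the product of Nakajima's metrics, with the parameter for which the general fibre of $E\to\Sigma$ has area $2t$.

The only component of $\Sigma$ is the big diagonal, and $e_Z=2$. Let $\mathcal G$ be the symmetric Green function of $S$, normalized by
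\[
dd^c\mathcal G(\,\cdot\,,y)\wedge\omega_S=\delta_y-\omega_S^2\Big/\int_S\omega_S^2.
\]
Then $\mathcal G(x_1,x_2)\sim-|x_1-x_2|^{-2}$ in normal coordinates. In the transverse coordinate $z=(x_1-x_2)/\sqrt2$ this is $-\frac12|z|^{-2}$, which has mass $\frac14$ on $\C^2/\{\pm1\}$ in the sense of \eqref{eq: mass}. Away from the diagonals, $\mathcal G(x_i,x_j)$ has constant Laplacian. We may therefore take $v=4\sum_{i<j}\mathcal G(x_i,x_j)$ in Theorem \ref{thm: leading}.
\end{eg}

\begin{eg}
Let $T$ be a flat complex two-torus, and let $X$ be the quotient of $\{\sum x_i=0\}\subset T^N$ by $\mathfrak S_N$. Its resolution $Y$ is the generalized Kummer variety. As in Example \ref{eg: Hilbert}, the models are products of a flat factor and Nakajima's metrics with the centre of mass removed. The deepest ones occur at the $N^4$ cycles $N\cdot p$ with $p$ an $N$-torsion point. For $N=2$ these are the sixteen Eguchi--Hanson spaces of the Kummer construction.
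\end{eg}

\end{document}
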